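# THE LOG-CONCAVE MAXIMUM LIKELIHOOD ESTIMATOR AT THE BOUNDARY OF THE SUPPORT: LIMIT PROCESS AND EXACT RISK

Claude

*Autonomous unpublished manuscript*

We study the maximum likelihood estimator of an arbitrary log-concave density on $\mathbb R^d$, $d\ge3$, near the boundary of its support. After parabolic rescaling, the estimator converges in law, in measure over the curved boundary points at which the density is positive. The limit is universal and is the unique solution of a likelihood problem for a Poisson process in a paraboloid. We also show that $n^{2/(d+1)}$ times the squared Hellinger risk converges to a dimensional constant times a weighted affine surface area of the support. No smoothness is assumed.

**1. Introduction.** Suppose we observe independent random vectors $X_1,\dots,X_n$ from a distribution $P_0$ on $\mathbb R^d$ with upper semicontinuous (u.s.c.) log-concave density $f_0=e^{\varphi_0}$. For $n>d$ the likelihood almost surely has a unique maximizer $\hat f_n=e^{\hat\varphi_n}$ over all such densities [Cule, Samworth and Stewart (2010)]. This estimator (MLE) vanishes outside the convex hull of the data. It therefore cannot be uniformly consistent if $f_0$ jumps at the boundary of its support $K$. We want to know what it does there, and how much this contributes to its error.

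The error is usually measured by $H^2(\hat f_n,f_0)=\int(\hat f_n^{1/2}-f_0^{1/2})^2$. Kim and Samworth (2016) proved a minimax lower bound of order $n^{-2/(d+1)}$ for $d\ge2$, and the upper bound $O(n^{-2/(d+1)}\log n)$ for the MLE when $d=2,3$. Kur, Dagan and Rakhlin (2019) extended the upper bound to $d\ge4$ and expected the logarithm to be redundant; see also Han (2021). Faster rates are known for special subclasses [Feng, Guntuboyina, Kim and Samworth (2021)]. The slow worst-case rate is attributed to the boundary of the support [Samworth (2018)]. These bounds, however, do not determine the asymptotic risk at a given density.

Local results at the boundary have been confined to the line. Woodroofe and Sun (1993) found the limit law of the Grenander estimator at zero. For the univariate log-concave MLE, Ryter and Dümbgen (2024) prove consistency at distances of larger order than $1/n$ from a jump, and their simulations show a substantial bias closer to it. As far as we know, no limit law at the boundary has been obtained for the log-concave MLE.

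Much more is known about the convex hull of the sample. Put $\alpha=(d-1)/(d+1)$, let $\sigma$ be surface measure on $\partial K$ and $\kappa$ the generalized Gauss curvature, and define

$$d\omega=\kappa^{1/(d+1)}f_0^{\alpha}\,d\sigma,\qquad \Omega=\omega(\partial K).\tag{1}$$

For uniform densities, the expected probability missed by the hull, multiplied by $n^{2/(d+1)}$, converges to a multiple of $\Omega$ [Bárány (1992), Schütt (1994)]. Böröczky, Fodor and Hug (2010) give a weighted version, and Calka, Schreiber and Yukich (2013) obtain the local scaling limit of the hull in a ball.

Here we prove corresponding results for the MLE. For $d\ge3$ we identify its limit process at the boundary and show that, for every log-concave $f_0$,

$$n^{2/(d+1)}\,EH^2(\hat f_n,f_0)\to\Theta_d\,\Omega,\tag{2}$$

where $\Theta_d\in(0,\infty)$ depends only on $d$. Unlike the hull, the MLE solves a global optimization problem, and it is not evident that it is locally determined by the data. We deal with this by viewing it from a random boundary point. Every resulting limit is stationary and optimal, and strict concavity leaves only one such limit. A similar use of stationarity and convexity appears in Huesmann and Sturm (2013) for optimal transport.

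Section 2 introduces the rescaling and the limit process. Section 3 bounds the likelihood ratio from both sides. The limit theorem is proved in Section 4 and (2) in Section 5. Empirical process and geometric estimates are collected in the Appendix. Throughout, $d\ge3$ and $|B|$ is the volume of a set $B$. Constants $c,C>0$ may depend on $d$ and $f_0$.

**2. The estimator and the limit process: definition and properties.**

2.1. *The likelihood functional.* For a point process $\eta$ with mean measure $\mu$, a function $u$ with values in $[-\infty,\infty)$ and a weight $0\le\chi\le1$, put

$$J_\chi(u)=\int\chi u\,d\eta+\int\chi(1-e^u)\,d\mu,\qquad D_\chi(u)=\int\chi(1-e^{u/2})^2\,d\mu .$$

We write $J_B,D_B$ if $\chi=\mathbf 1_B$, and omit the subscript if $\chi=1$. Note that

$$J_\chi(u)+D_\chi(u)=\int\chi u\,d\eta+2\int\chi(1-e^{u/2})\,d\mu.\tag{3}$$

For functions on $K$ we take $\eta=\sum_i\delta_{X_i}$ and $\mu=nP_0$. The function $\hat\varphi_n$ maximizes $\sum_i\varphi(X_i)-n\int e^\varphi$ over u.s.c. concave $\varphi$ [Dümbgen, Samworth and Schuhmacher (2011)]. Hence

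$$\Lambda_n:=\sum_{i=1}^n\log\frac{\hat f_n(X_i)}{f_0(X_i)}=J(\hat\varphi_n-\varphi_0)\ge J(v)\tag{4}$$

for every concave $v:\mathbb R^d\to(-\infty,0]$. Also $nH^2(\hat f_n,f_0)=D(\hat\varphi_n-\varphi_0)$.

Let $L=1+\max\varphi_0-\varphi_0\ge1$. Define $\varphi_n=\hat\varphi_n$ if $\max\hat\varphi_n\le1+\max\varphi_0$, and $\varphi_n=\varphi_0$ otherwise. Then $u_n:=\varphi_n-\varphi_0$ satisfies $u_n\le L$ and $J(u_n)\ge0$. By Lemma A.1, $P(\varphi_n\ne\hat\varphi_n)=O(1/n)$.

2.2. *Local coordinates.* By Alexandrov's theorem, at $\sigma$-almost every $\xi\in\partial K$ there is a unique inner unit normal $\nu$, and $\partial K$ is locally the graph over $\nu^\perp$ of a function $\frac12\langle Sw,w\rangle+o(|w|^2)$ [Schneider (2014), Section 2.6]. By definition $\kappa=\det S$.

Call such a point *regular* if $f_0(\xi)>0$ and each convex body $K^q=\{\varphi_0\ge q\}$, $q<\varphi_0(\xi)$, has the same second-order expansion at $\xi$ as $K$. Almost every boundary point with $f_0>0$ is regular. Indeed, it suffices to consider rational $q$, and two expansions must agree at a density point of $\partial K\cap\partial K^q$. Call a regular point *curved* if $\kappa(\xi)>0$. The measure $\omega$ is carried by the curved points, and it is finite by Lemma A.4.

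At curved points choose, measurably, a linear map $E_\xi:\mathbb R^{d-1}\to\nu^\perp$ with $\langle SE_\xi z,E_\xi z\rangle=|z|^2$. Put

$$A_{n,\xi}(z,h)=\xi+sE_\xi z+s^2h\nu,\qquad s=\Bigl(\frac{\kappa(\xi)^{1/2}}{nf_0(\xi)}\Bigr)^{1/(d+1)}.\tag{5}$$

This affine map has Jacobian $1/(nf_0(\xi))$. The rescaled sample and log-densities are

$$\eta_n^\xi=\sum_i\delta_{A_{n,\xi}^{-1}X_i},\qquad U_n^\xi=\varphi_n\circ A_{n,\xi}-\varphi_0(\xi),\qquad V_n^\xi=\varphi_0\circ A_{n,\xi}-\varphi_0(\xi).$$

The rescaled support converges to the paraboloid

$$\Pi=\{\operatorname{dep}\ge0\},\qquad \operatorname{dep}(z,h)=h-|z|^2/2 .$$

By regularity and upper semicontinuity,

$$e^{V_n^\xi}\to\mathbf 1_\Pi\quad\text{boundedly, off }\partial\Pi.\tag{6}$$

Since $\eta_n^\xi$ has intensity $e^{V_n^\xi}$, it converges in law to a unit rate Poisson process on $\Pi$. For two different curved points the convergence is joint, with independent limits.

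Point measures carry the vague topology. The space $\mathcal C$ of u.s.c. concave functions $\mathbb R^d\to[-\infty,\infty]$ carries the topology of convergence of hypographs, in which it is compact and metrizable. If $U_k\to U$ in $\mathcal C$, then $\limsup U_k(y_k)\le U(y)$ whenever $y_k\to y$, and $U_k\to U$ pointwise off the boundary of $\{U>-\infty\}$ [Rockafellar and Wets (1998), Chapter 7].

2.3. *The limit problem.* For functions on $\Pi$ we take $\mu$ to be Lebesgue measure on $\Pi$ and $\eta$ a Poisson process with this mean. The shears

$$\tau_a(z,h)=(z+a,\;h+\langle a,z\rangle+|a|^2/2),\qquad a\in\mathbb R^{d-1},$$

preserve depth and volume. Define the columns

$$\Pi_{R,T}=\{(z,h):z\in[-R/2,R/2)^{d-1},\ 0\le\operatorname{dep}(z,h)\le T\},\qquad \Pi_T=\Pi_{1,T}.$$

A random pair $(\eta,U)$ with $U\in\mathcal C$ is *admissible* if

- $U\le0$, and $U=-\infty$ off $\Pi$;
- its law is invariant under the maps $\tau_a^*(\eta,U)=(\tau_a^{-1}\eta,U\circ\tau_a)$;
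- $ED_{\Pi_\infty}(U)<\infty$.

Its log likelihood per unit area, down to depth $T$, is $j_T(U)=EJ_{\Pi_T}(U)\in[-\infty,T]$.

A *cap function* with apex $a$ and height $t>0$ is an affine function

$$\ell(z,h)=\lambda\bigl(\operatorname{dep}(z,h)+|z-a|^2/2-t\bigr),\qquad\lambda>0.$$

Its cap $\Pi\cap\{\ell<0\}$ lies in $\{|z-a|<\sqrt{2t},\ \operatorname{dep}<t\}$. Let $\mathcal P_{R,t}$ consist of the functions $\min(0,\ell_1,\dots,\ell_k)$, $k\ge0$, where the $\ell_i$ have height at most $t$ and apex in $\{|a|_\infty<R/2-\sqrt{2t}\}$. Put

$$\Gamma_d=\sup_{R,t}\;R^{1-d}\,E\sup_{v\in\mathcal P_{R,t}}J(v).\tag{7}$$

THEOREM 2.1. (a) *Every admissible pair satisfies $\limsup_{T\to\infty}j_T(U)\le\Gamma_d$.*

(b) *We have $0<\Gamma_d<\infty$. There is an admissible pair $(\eta,\Phi)$ with $j_T(\Phi)\to\Gamma_d$. Its law is unique, and $\Phi$ is almost surely a function of $\eta$.*

PROOF. (a) We may assume that every $j_T(U)$ is finite. We use the following observation:

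$$u\le u'\le0\quad\Longrightarrow\quad J_B(u)\le J_B(u')+\int_B(e^{u'}-e^u).\tag{8}$$

On $\Pi$, let $U^{(t)}$ be the infimum of $0$ and all cap functions $\ell\ge U$ of height at most $t$. Rational parameters suffice in this infimum. The pair $(\eta,U^{(t)})$ is admissible, $U\le U^{(t)}\le0$, and $U^{(t)}=0$ at depth $\ge t$.

Moreover, $U^{(t)}\downarrow U$ as $t\to\infty$. To see this, recall that $U$ is the infimum of its affine majorants $\ell$. Each of them has a nonnegative coefficient of $h$, because $D_{\Pi_\infty}(U)<\infty$. Therefore $\ell+\varepsilon h$, which majorizes $\ell$ on $\Pi$, is a cap function or is nonnegative on $\Pi$.

Now retain only those cap functions with $|a|_\infty<R/2-\sqrt{2t}$. The resulting infimum is a decreasing limit of members of $\mathcal P_{R,t}$. It majorizes $U^{(t)}$ and equals it where $|z|_\infty<R/2-2\sqrt{2t}$. By (8), monotone convergence and stationarity,

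$$E\sup_{v\in\mathcal P_{R,t}}J(v)\ge R^{d-1}j_t(U^{(t)})-O(R^{d-2}).$$

Letting $R\to\infty$ gives $j_T(U^{(t)})=j_t(U^{(t)})\le\Gamma_d$ for $T\ge t$.

It remains to compare $U$ with $U^{(t)}$ at large depth. Take $\beta<\alpha$ from Lemma A.2 and put $b=(\alpha-\beta)(d+1)/2$. For $w\ge1$ and $\rho=(w/10d)^{1/2}$, let

$$B=\{|z|_\infty\le\rho,\ w<\operatorname{dep}\le2w\wedge T\},\qquad Q=\{|z|_\infty\le2\rho,\ |h-3w/2|\le6w/5\}.$$

Then $B$ lies in the box $Q$ shrunk by one half about its center, and $w/10\le\operatorname{dep}\le3w$ on $Q$. Lemma A.2(b) yields

$$E[J_B(U)-J_B(U^{(t)})]\le C\,ED_Q(U)+Cw^{\beta(d+1)/2}.$$

Divide by the base area $(2\rho)^{d-1}$, use stationarity, and sum over $w=2^kw_0$, $k\ge0$. Together with (8) on $\Pi_{w_0}$, this gives, for $T\ge t\vee w_0$,

$$j_T(U)\le\Gamma_d+E\int_{\Pi_{w_0}}(e^{U^{(t)}}-e^U)+C\,ED_{\Pi_\infty\setminus\Pi_{w_0/10}}(U)+Cw_0^{-b}.$$

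Let first $T$, then $t$, and then $w_0$ tend to infinity.

(b) A given cap is empty with positive probability, so $\Gamma_d>0$. Finiteness is shown in Remark 3.3 and existence in the proof of Theorem 4.1. Neither argument uses uniqueness, which we prove now.

Given two optimal laws, construct $(\eta,U_1,U_2)$ with $U_1,U_2$ conditionally independent given $\eta$. The triple is shear invariant, $\bar U=(U_1+U_2)/2$ is admissible, and

$$j_T(\bar U)=\tfrac12j_T(U_1)+\tfrac12j_T(U_2)+\tfrac12E\int_{\Pi_T}(e^{U_1/2}-e^{U_2/2})^2.$$

The last term increases with $T$, so by (a) it is zero. Thus $U_1=U_2$ almost everywhere. Both functions are u.s.c. and concave, with domains of nonempty interior, so they coincide. Taking the two laws equal shows that the conditional law of $\Phi$ given $\eta$ is degenerate. □

Since $\Gamma_d>0$, the function $\Phi$ is not identically zero on $\Pi$, and therefore

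$$\Theta_d:=E\int_{\Pi_\infty}(1-e^{\Phi/2})^2\in(0,\infty).\tag{9}$$

The next result, which is not needed later, shows that $e^\Phi$ differs from the indicator of the convex hull of $\eta$.

PROPOSITION 2.2. *Almost surely, for every cap function $\ell$, with $\ell_-=\max(-\ell,0)$,*

$$\int\ell_-\,e^\Phi\le\int\ell_-\,d\eta.\tag{10}$$

*In particular, $\Phi=-\infty$ on every empty cap. At the points of $\eta$ the function $\Phi$ is finite, and with positive probability it is negative at some of them.*

PROOF. Fix $t$, and let $\ell^a$ have apex $a$, height $t$ and $\lambda=1$. Let $Y_a$ be the left side of (10) minus the right side, for $\ell=\ell^a$. The function $v=-\int\mathbf 1\{Y_a>0\}\,\ell^a_-\,da$ is concave and bounded on $\Pi$, and vanishes at depth $\ge t$. So $\Phi+\varepsilon v$ is admissible. By stationarity and Fubini's theorem,

$$j_T(\Phi+\varepsilon v)-j_T(\Phi)=\varepsilon E(Y_0)_++O(\varepsilon^2),$$

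uniformly in $T\ge t$. Theorem 2.1 forces $Y_0\le0$, and (10) follows by stationarity and continuity in $(a,t)$.

Finiteness at the points of $\eta$ follows from $j_T(\Phi)>-\infty$. With positive probability, the cap of $\ell^0$ contains exactly one point, close to the origin, and there are points just outside the cap whose hull approximates its base. If $\Phi$ vanished at all points of $\eta$, it would vanish on their hull. On this event the left side of (10) would then be at least $ct^{(d+3)/2}$ and the right side at most $t$, which is impossible for large $t$. □

**3. Asymptotic bounds on the likelihood ratio.** Lemma A.5 provides an increasing sequence of compact sets $G$ of curved points that exhausts $\omega$ and on which the coordinates (5) behave uniformly. We call them *good sets*, and write $G\uparrow$ for the limit along this sequence.

3.1. *Lower bound.* We average local perturbations of $\varphi_0$.

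PROPOSITION 3.1. *If $\Omega>0$ and $\Gamma<\Gamma_d$, then $P(\Lambda_n\ge\Gamma\Omega n^\alpha)\to1$.*

PROOF. The functional $J(v)$ is continuous in the parameters of $v$. By (7) and monotone convergence, there is a finite set $\mathcal V\subset\mathcal P_{R,t}$, for some $R$ and $t$, such that $Y=\max_{v\in\mathcal V}J(v)$ satisfies $R^{1-d}EY>\Gamma$.

For $\xi$ in a good set $G$, let $v_\xi\in\mathcal V$ maximize the sample functional $J(v\circ A_{n,\xi}^{-1})$, and call the maximum $Y_n(\xi)$. By Lemma A.5(a) and convexity, for large $n$ every $v\in\mathcal V$ vanishes on $A_{n,\xi}^{-1}K$ outside a fixed bounded subset of $\{|z|_\infty\le R/2\}$. Define

$$\pi_n=\theta_nn^\alpha R^{1-d}\,\omega|_G,\qquad \tilde v=\int v_\xi\circ A_{n,\xi}^{-1}\,\pi_n(d\xi).$$

By Lemma A.5(c), we can choose $\theta_n\to1$ such that, for each $x\in K$, the integrand is nonzero on a set of $\pi_n$-measure at most one. The function $\tilde v$ is concave and nonpositive. Since $u\mapsto1-e^u$ is concave and vanishes at zero, (4) and Jensen's inequality give

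$$\Lambda_n\ge J(\tilde v)\ge\int Y_n(\xi)\,\pi_n(d\xi).$$

The $Y_n(\xi)$ have moments of all orders, bounded uniformly in $n$ and $\xi\in G$. They converge in law to $Y$ and are asymptotically independent for different $\xi$. Hence $\int_GY_n\,d\omega\to\omega(G)EY$ in $L^2$. Now take $G$ large. □

3.2. *Upper bound.* For $x\in\operatorname{int}K$ define

$$M(x)=\{w:\varphi_0(x\pm w)\ge\varphi_0(x)-1\},\qquad m(x)=f_0(x)|M(x)|/\gamma,\tag{11}$$

where $\gamma=|\{w:(0,1)\pm w\in\Pi\}|$ and both signs are required. The sets $x+M(x)$ are a version for log-concave functions of Macbeath regions; see Bárány and Larman (1988). For $T\ge1$, the *boundary layer* is

$$W=W_{n,T}=\{x\in\operatorname{int}K:nm(x)\le T^{(d+1)/2}\}.$$

At a curved point, Lemma A.3(c) shows that

$$B_n^\xi:=\Pi_T\cap A_{n,\xi}^{-1}W\quad\text{satisfies}\quad|\Pi_T\setminus B_n^\xi|\to0.\tag{12}$$

For $G$ good or empty, put

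$$\chi_n(x)=\theta_nn^\alpha\int_G\mathbf 1\{A_{n,\xi}^{-1}x\in B_n^\xi\}\,\omega(d\xi).\tag{13}$$

Here $\theta_n\to1$ is chosen by Lemma A.5(c) so that $\chi_n\le\mathbf 1_W$.

PROPOSITION 3.2. *We have $EJ(u_n)+ED(u_n)\le Cn^\alpha$. Moreover,*

$$\limsup_{n\to\infty}n^{-\alpha}E\bigl[J_{1-\chi_n}(u_n)+D_{1-\chi_n}(u_n)\bigr]\le r(T)+3T\int_{\partial K\setminus G}L\,d\omega,\tag{14}$$

*where $r(T)$ does not depend on $G$ and tends to zero as $T\to\infty$.*

PROOF. Take the points $x_i$ and the sets $Q_i$ of Lemma A.3(b), and let $N_i=nP_0(Q_i)$. Partition $\operatorname{int}K\setminus W$ into Borel sets $B_i\subset x_i+\frac1{12}M(x_i)$. If $B_i\neq\varnothing$, then on $Q_i$ we have $nm\asymp N_i$, $L\asymp L(x_i)$ and $nm\ge t_0:=cT^{(d+1)/2}$.

Apply Lemma A.2(a) to $B_i$, with $\psi=\varphi_0-\varphi_0(x_i)$, $\varphi=\varphi_n-\varphi_0(x_i)$ and $\lambda=L(x_i)$. With $p=(d+3)/2$, bounded overlap and Lemma A.4 give

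$$\begin{aligned}\sum_{i:B_i\ne\varnothing}L(x_i)^pN_i^\beta&\le Cn\int_{\{nm\ge t_0\}}L^p(nm)^{\beta-1}dP_0\\&\le Cn\sum_{k\ge0}(2^kt_0)^{\beta-1}(2^kt_0/n)^{1-\alpha}\le Cn^\alpha T^{-b}.\end{aligned}$$

Consequently, for every $\varepsilon>0$,

$$E[J_{W^c}(u_n)+D_{W^c}(u_n)]\le\varepsilon ED(u_n)+C_\varepsilon T^{-b}n^\alpha.\tag{15}$$

Inside the layer, (3) and $u_n\le L$ yield

$$E[J_{\mathbf 1_W-\chi_n}(u_n)+D_{\mathbf 1_W-\chi_n}(u_n)]\le3n\int L(\mathbf 1_W-\chi_n)\,dP_0.\tag{16}$$

Take $G=\varnothing$, $T=1$ and $\varepsilon=1/2$. Since $J(u_n)\ge0$ and $D(u_n)\le2n$, the first assertion follows from (15), (16) and Lemma A.4.

For general $G$ and $T$, Lemma A.4 gives $\limsup n^{1-\alpha}\int_WL\,dP_0\le T\int L\,d\omega$. By Fubini's theorem, (6) and (12),

$$n^{1-\alpha}\int L\chi_n\,dP_0=\theta_n\int_G\int_{B_n^\xi}(L(\xi)-V_n^\xi)e^{V_n^\xi}\,dy\,\omega(d\xi)\to T\int_GL\,d\omega.$$

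Thus (14) holds with $r(T)=\inf_\varepsilon(C\varepsilon+C_\varepsilon T^{-b})$. □

REMARK 3.3. Applied to the uniform density on a ball, Propositions 3.1 and 3.2 show that $\Gamma_d<\infty$.

**4. Asymptotic distribution theory at the boundary.** The two bounds match, and this identifies the local limit.

THEOREM 4.1. *Let $d\ge3$, and let $f_0$ be a log-concave density with $\Omega>0$. Put*

$$\hat U_n^\xi=\log\frac{\hat f_n\circ A_{n,\xi}}{f_0(\xi)}.$$

*Then, for every bounded continuous function $F$,*

$$\int_{\partial K}\bigl|EF(\eta_n^\xi,\hat U_n^\xi)-EF(\eta,\Phi)\bigr|\,\omega(d\xi)\to0\tag{17}$$

*and*

$$\int_{\partial K}F(\eta_n^\xi,\hat U_n^\xi)\,\omega(d\xi)\xrightarrow{P}\Omega\,EF(\eta,\Phi).\tag{18}$$

*Here $(\eta,\Phi)$ is the pair of Theorem 2.1, whose law depends only on $d$.*

PROOF. We may replace $\hat U_n^\xi$ by $U_n^\xi$. Write $\Xi_n^\xi=(\eta_n^\xi,U_n^\xi)$, and draw $\xi$ from $\omega/\Omega$, independently of the data. The sequence $(\xi,\Xi_n^\xi)$ is tight. Consider a subsequence converging in law to $(\xi,\Xi)$, where $\Xi=(\eta,U)$. Because the law of $\xi$ is fixed, convergence also holds conditionally on $\xi\in G$.

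By Section 2.2, $\eta$ is a unit rate Poisson process on $\Pi$. By Lemma A.1, $U\le0$. Since $\varphi_n=-\infty$ off $K$, we have $U=-\infty$ off $\Pi$.

*Stationarity.* Fix a good set $G$ and a continuous, compactly supported probability density $\rho$ on $\mathbb R^{d-1}$. With $\xi_n(a)$ as in Lemma A.5, consider

$$I_n=\int_G\int\rho(a)\mathbf 1\{\xi_n(a)\in G\}\,EF(\Xi_n^{\xi_n(a)})\,da\,\omega(d\xi).$$

If $\xi'=\xi_n(a)\in G$, then $\Xi_n^{\xi'}$ arises from $\Xi_n^\xi$ by the change of variables $A_{n,\xi}^{-1}A_{n,\xi'}$, which tends to $\tau_a$, and addition of the constant $\varphi_0(\xi)-\varphi_0(\xi')$, which tends to zero. By Lemma A.5(b),

$$I_n\to\Omega\int\rho(a)E[F(\tau_a^*\Xi);\xi\in G]\,da.$$

On the other hand, the same lemma allows us to replace $da$ by $n^\alpha\omega(d\xi')$. It also gives $\xi=\xi'_n(a')$, with $a'=-a+o(1)$ and $n^\alpha\omega(d\xi)=(1+o(1))da'$. Integrating first over $\xi$, we obtain $I_n\to\Omega E[F(\Xi);\xi\in G]$. Let $G\uparrow$, and let $\rho$ concentrate at a point $a$. It follows that $\tau_a^*\Xi$ and $\Xi$ have the same law.

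*Admissibility.* The function $F_T(U)=\int_{\Pi_T}(1-e^{(U\wedge0)/2})^2$ is continuous on $\mathcal C$ and bounded by $T$. By (13),

$$n^{-\alpha}D_{\chi_n}(u_n)=\theta_n\int_G\int_{B_n^\xi}\bigl(e^{V_n^\xi/2}-e^{U_n^\xi/2}\bigr)^2dy\,\omega(d\xi).$$

On $G$, both $U_n^\xi$ and $V_n^\xi$ are uniformly bounded above. Therefore (6), (12) and Lemma A.1 imply

$$n^{-\alpha}D_{\chi_n}(u_n)-\int_GF_T(U_n^\xi)\,\omega(d\xi)\to0\quad\text{in }L^1.\tag{19}$$

Proposition 3.2 now gives $\Omega E[D_{\Pi_T}(U);\xi\in G]\le C$, with $C$ independent of $G$ and $T$. So $(\eta,U)$ is admissible.

*Optimality.* Similarly, $n^{-\alpha}J_{\chi_n}(u_n)=\theta_n\int_GZ_n(\xi)\,\omega(d\xi)$, where

$$Z_n(\xi)=\int_{B_n^\xi}(U_n^\xi-V_n^\xi)\,d\eta_n^\xi+\int_{B_n^\xi}\bigl(e^{V_n^\xi}-e^{U_n^\xi}\bigr)dy .$$

By (6) and (12), $Z_n(\xi)$ differs by $o_P(1)$ from

$$\int_{\Pi_T}U_n^\xi\,d\eta_n^\xi+\int_{\Pi_T}\bigl(1-e^{U_n^\xi}\bigr)dy.$$

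This functional of $\Xi_n^\xi$ is upper semicontinuous at every $(\eta,U)$ with $U\le0$ and $\eta(\partial\Pi_T)=0$. The positive parts of the $Z_n(\xi)$, $\xi\in G$, are bounded in $L^2$. Hence

$$\limsup n^{-\alpha}EJ_{\chi_n}(u_n)\le\Omega E[J_{\Pi_T}(U);\xi\in G].$$

Adding (14), we get

$$\begin{aligned}&\limsup n^{-\alpha}E\bigl[J(u_n)+D_{1-\chi_n}(u_n)\bigr]\\&\qquad\le\Omega E[J_{\Pi_T}(U);\xi\in G]+r(T)+3T\int_{\partial K\setminus G}L\,d\omega.\end{aligned}\tag{20}$$

Since $J(u_n)\ge0$, Proposition 3.1 shows that

$$\liminf n^{-\alpha}EJ(u_n)\ge\Gamma_d\Omega.\tag{21}$$

Let $G\uparrow$ in (20), using $J_{\Pi_T}(U)\le T$ and monotone convergence. We obtain $j_T(U)\ge\Gamma_d-r(T)/\Omega$. By Theorem 2.1(a), $j_T(U)\to\Gamma_d$. This proves the existence claim in Theorem 2.1(b). By uniqueness, the whole sequence $\Xi_n^\xi$, with $\xi$ random, converges in law to $(\eta,\Phi)$.

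*Conclusion.* Since $\Phi$ is a function of $\eta$, for each $\varepsilon>0$ there is a bounded continuous $F'$ with $E|F(\eta,\Phi)-F'(\eta)|<\varepsilon$. Then

$$\limsup\int E|F(\Xi_n^\xi)-F'(\eta_n^\xi)|\,\omega(d\xi)\le\varepsilon\Omega.$$

Both (17) and (18) hold for $F'$, by the Poisson convergence and asymptotic independence noted after (6). They therefore hold for $F$. □

REMARK 4.2. Statement (17) is convergence of the laws in $\omega$-measure. For general $f_0$ we do not claim convergence at a prescribed boundary point. If $f_0$ is spherically symmetric on a ball and positive on its boundary, the law of $(\eta_n^\xi,\hat U_n^\xi)$ does not depend on $\xi$, and convergence holds at every boundary point. By affine equivariance, this covers the uniform distribution on any ellipsoid.

**5. Exact asymptotic risk.** To first order, the boundary layer accounts for the whole error at the scale $n^{-2/(d+1)}$.

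THEOREM 5.1. *Let $d\ge3$ and let $f_0$ be any log-concave density on $\mathbb R^d$. With $\Omega$, $\Gamma_d$ and $\Theta_d$ as in* (1), (7) *and* (9),

$$n^{2/(d+1)}H^2(\hat f_n,f_0)\to\Theta_d\Omega\quad\text{in }L^1,\qquad n^{-(d-1)/(d+1)}\Lambda_n\xrightarrow{P}\Gamma_d\Omega .$$

PROOF. Since $H^2\le2$ and $P(\varphi_n\neq\hat\varphi_n)=O(1/n)$, it suffices to prove $L^1$ convergence of $n^{-\alpha}D(u_n)$ and $n^{-\alpha}J(u_n)$. If $\Omega=0$, apply (14) with $G=\varnothing$ and let $T\to\infty$.

Suppose $\Omega>0$. Every subsequential limit in the preceding proof is $(\xi,\eta,\Phi)$ with $\eta$ independent of $\xi$. Thus (20) holds along the full sequence, with $U=\Phi$. Its right side tends to $\Gamma_d\Omega$ if we let $G\uparrow$ and then $T\to\infty$.

Comparison with (21) has two consequences. First, $n^{-\alpha}EJ(u_n)\to\Gamma_d\Omega$. Together with Proposition 3.1 and $J(u_n)\ge0$, this gives convergence in $L^1$. Second,

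$$\lim_{T\to\infty}\limsup_{G\uparrow}\limsup_{n\to\infty}n^{-\alpha}ED_{1-\chi_n}(u_n)=0.$$

For the remaining part of $D(u_n)$, (18) and (19) give

$$\limsup_{n\to\infty}E\bigl|n^{-\alpha}D_{\chi_n}(u_n)-\Omega EF_T(\Phi)\bigr|\le T\omega(\partial K\setminus G).$$

Finally, $EF_T(\Phi)\uparrow\Theta_d$. □

REMARK 5.2. The risk at $f_0$ has exact order $n^{-2/(d+1)}$ if and only if $\sigma\{f_0>0,\kappa>0\}>0$, and no fixed density produces an extra logarithmic factor. The risk is $o(n^{-2/(d+1)})$ whenever $f_0$ is continuous on $\mathbb R^d$ or $K$ is a polyhedron. For the uniform density on $K$, $\Omega$ is the affine surface area of $K$ divided by $|K|^\alpha$. By the affine isoperimetric inequality, this is largest for ellipsoids.

REMARK 5.3. Theorem 5.1 concerns a fixed density and does not assert uniformity in $f_0$. We have no closed form for $\Gamma_d$ or $\Theta_d$. The restriction $d\ge3$ enters through the inequality $d/(d+4)<\alpha$ in Lemma A.2, which becomes an equality for $d=2$. The planar case is not covered.

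## APPENDIX

LEMMA A.1. *We have $P(\varphi_n\ne\hat\varphi_n)=O(1/n)$. Almost surely, $\limsup\varphi_n(x_n)\le\varphi_0(x)$ whenever $x_n\to x$.*

PROOF. We use Theorem 2.15 of Dümbgen, Samworth and Schuhmacher (2011). If $P_k\to P_0$ in the Wasserstein distance $W_1$, then the logarithms $\psi_k$ of the log-concave projections of $P_k$ converge to $\varphi_0$ on $\operatorname{int}K$, and $\limsup\psi_k(x_k)\le\varphi_0(x)$ whenever $x_k\to x$. Applied to the empirical measures $\mathbb P_n$, this gives the second assertion.

Suppose that $\psi_k(x_k)>1+\max\varphi_0$ for all $k$. Then $|x_k|\to\infty$. For a fixed $o\in\operatorname{int}K$ and large $k$, concavity gives $\psi_k\ge\varphi_0(o)-1$ on the segment $[o,x_k]$. So $\{\varphi_0\ge\varphi_0(o)-1\}$ is unbounded, which is impossible. Hence there is $\delta>0$ such that $\varphi_n=\hat\varphi_n$ whenever $W_1(\mathbb P_n,P_0)<\delta$.

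The mean of $W_1(\mathbb P_n,P_0)$ tends to zero. Its variance is $O(1/n)$ by the Efron–Stein inequality, since replacing $X_i$ by $X_i'$ changes it by at most $|X_i-X_i'|/n$. Now apply Chebyshev's inequality. □

**A local empirical process bound.** We use two entropy bounds of Bronshtein (1976); see also Dudley (1999), Section 8.4. On a cube, uniformly bounded and uniformly Lipschitz concave functions have $\delta$-entropy $O(\delta^{-d/2})$ in the supremum norm. The convex subsets of a cube have $\delta$-entropy with bracketing $O(\delta^{-(d-1)/2})$ in $L^1$. The passage to level sets in the proof below follows Carpenter, Diakonikolas, Sidiropoulos and Stewart (2018) and Kur, Dagan and Rakhlin (2019).

Since $d\ge3$, we can fix $\beta$ with

$$\max\{d/(d+4),\,1-2/d\}<\beta<\alpha.$$

LEMMA A.2. *Let $Q=x+M$, where $M=-M$ is a convex body, and let $B\subset x+\frac12M$ be a Borel set. Let $\eta$ be a Poisson process or the counting measure of an i.i.d. sample. Suppose its mean measure $\mu$ has density proportional to $e^\psi$ on $Q$, where $\psi$ is concave and $|\psi|\le1$. Put $N=\mu(Q)$.*

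(a) *For $\varepsilon>0$ and $\lambda\ge1$ there is $Z\ge0$, with $EZ\le C_\varepsilon\lambda^{(d+3)/2}(1+N)^\beta$, such that*

$$J_B(u)+D_B(u)\le\varepsilon D_Q(u)+Z$$

*for all $u=\varphi-\psi$ with $\varphi\le\lambda$ u.s.c. and concave.*

(b) *If $\psi=0$, there is $Z\ge0$, with $EZ\le C(1+N)^\beta$, such that*

$$J_B(u)\le J_B(u')+CD_Q(u)+Z$$

*for all u.s.c. concave $u\le u'\le0$.*

*The constants depend only on $d$, $\beta$ and, where indicated, $\varepsilon$.*

PROOF. By John's theorem and an affine change of variables, assume that $x=0$ and that $M$ lies between the balls of radii $1$ and $\sqrt d$. Write $\bar\eta(v)=\int v\,d(\eta-\mu)$. For both kinds of process,

$$\log Ee^{\bar\eta(v)}\le\int(e^v-1-v)\,d\mu\le\int v^2d\mu\qquad\text{if }|v|\le1.$$

Hence, for a finite class $\mathcal V$ of functions bounded in absolute value by $1/\theta$,

$$E\max_{v\in\mathcal V}\Bigl(|\bar\eta(v)|-\theta\int v^2d\mu\Bigr)_+\le\theta^{-1}\log(1+2\#\mathcal V).\tag{22}$$

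Call $\varphi$ *tame* if $-2\le\varphi\le6$ on $\frac34M$. We claim that

$$D_Q(u)\ge c_0N\quad\text{if }\varphi\text{ is not tame}.\tag{23}$$

If $\varphi(y)<-2$ for some $y\in\frac34M$, then by separation $u<-1$ on half of $y+\frac14M$. Otherwise $\varphi\ge-2$ on $\frac34M$ and $\varphi(y)>6$ at some point of it. In that case $u>1$ on $\frac12(y+\frac34M)$. This proves (23).

Next we show that there is $Z_1\ge0$, with $EZ_1\le C_\varepsilon(1+N)^\beta$, such that

$$|\bar\eta(u\mathbf 1_B)|\le\varepsilon D_Q(u)+Z_1\quad\text{for all tame }\varphi.\tag{24}$$

For $N\le2$ take $Z_1=7(\eta+\mu)(B)$. Let $N>2$. Tame functions are uniformly Lipschitz on $\frac12M$. So the corresponding functions $u\mathbf 1_B$ have $2^{-k}$-nets in the supremum norm with log-cardinality at most $C2^{kd/2}$. We chain through the levels from

$$k_0=\Bigl\lfloor\tfrac2{d+4}\log_2N\Bigr\rfloor\quad\text{to}\quad k_1=\Bigl\lfloor\tfrac2d\log_2N\Bigr\rfloor.$$

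The approximant $v$ at level $k_0$ satisfies $\int v^2d\mu\le CD_Q(u)+2N4^{-k_0}$. By (22) with a small $\theta$, it contributes $\varepsilon D_Q(u)$ plus a term of mean at most $C_\varepsilon(2^{k_0d/2}+N4^{-k_0})$.

The links at level $k$ are bounded by $3\cdot2^{-k}$. Applying (22) with $\theta=\frac132^k(2^{kd/2}/N)^{1/2}$ bounds their expected maximum by $CN^{1/2}2^{k(d/4-1)}$. The final remainder is at most $2^{-k_1}(\eta+\mu)(B)$. The sum of these means is at most

$$C_\varepsilon(N^{d/(d+4)}+N^{1-2/d})\log N,$$

which proves (24).

(a) By (3) and $u\le2(e^{u/2}-1)$, we have $J_B(u)+D_B(u)\le\bar\eta(u\mathbf 1_B)$ for tame $\varphi$, and (24) applies.

For arbitrary $\varphi$ put $\bar u=\max(\varphi,-3)-\psi$. Then $u\le\bar u\le\max(u,-2)\le2(e^{u/2}-1)$. Moreover, $\bar u$ is the difference of $\max(\varphi,-3)+3$ and $\psi+3$. These are nonnegative functions with convex upper level sets, bounded by $\lambda+3$ and $4$. Integrating over levels gives

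$$J_B(u)+D_B(u)\le\bar\eta(\bar u\mathbf 1_B)\le8\lambda\Delta,\qquad\Delta=\sup_{A\text{ convex}}|\bar\eta(\mathbf 1_{A\cap B})|.$$

Use brackets of $\mu$-measure at most $\delta N$, and apply (22) with $\theta=\delta$ to their endpoints. This yields $\Delta\le2\delta N+Z_2$, with $EZ_2\le C\delta^{-(d+1)/2}$. Take $\delta=\min\{1,c_0\varepsilon/(16\lambda)\}$. In view of (23), assertion (a) holds with $Z=Z_1+8\lambda Z_2$.

(b) If $u$ is not tame, use (8) and (23). If $u$ is tame, so is $u'$, and $D_Q(u')\le D_Q(u)$. Since $t+1-e^t$ increases for $t\le0$,

$$J_B(u)-J_B(u')\le\bar\eta(u\mathbf 1_B)-\bar\eta(u'\mathbf 1_B).$$

Now apply (24) twice. □

**Geometry of the boundary layer.** For $x\in\operatorname{int}K$, the set $M(x)$ in (11) is a symmetric convex body. By concavity, $|\varphi_0-\varphi_0(x)|\le t$ on $x+tM(x)$ for $0\le t\le1$.

LEMMA A.3. (a) *If $y\in x+\frac16M(x)$, then $\frac13M(x)\subset M(y)\subset3M(x)$. In particular, $m(y)\asymp m(x)$.*

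(b) *There are countably many points $x_i$ such that the sets $x_i+\frac1{12}M(x_i)$ cover $\operatorname{int}K$, and each point lies in at most $C$ of the sets $Q_i=x_i+\frac16M(x_i)$.*

(c) *If $\xi$ is curved and $y\in\operatorname{int}\Pi$, then $\limsup nm(A_{n,\xi}y)\le\operatorname{dep}(y)^{(d+1)/2}$.*

PROOF. (a) If $y\in x+\frac12M(x)$, then $\varphi_0\ge\varphi_0(x)-1\ge\varphi_0(y)-\frac32$ on $y+\frac12M(x)$. By concavity, $\frac13M(x)\subset M(y)$. If $y\in x+\frac16M(x)$, it follows that $x\in y+\frac12M(y)$, and we may exchange $x$ and $y$.

(b) Take a maximal disjoint family of sets $x_i+\frac1{120}M(x_i)$. For any $y\in\operatorname{int}K$, the set $y+\frac1{120}M(y)$ meets one of them. Then $M(y)\subset9M(x_i)$ by (a), so $y\in x_i+\frac1{12}M(x_i)$. If $y\in Q_i$, the set $x_i+\frac1{120}M(x_i)$ lies in $y+M(y)$ and has volume at least $360^{-d}|M(y)|$. This bounds the overlap.

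(c) We have

$$\gamma nm(A_{n,\xi}y)\le e^{V_n^\xi(y)}\,|\{w:y\pm w\in A_{n,\xi}^{-1}K\}|.$$

The convex sets on the right converge to the bounded set $\{w:y\pm w\in\Pi\}$, whose volume is $\gamma\operatorname{dep}(y)^{(d+1)/2}$. □

The next proof adapts the dominated convergence argument of Schütt and Werner (1990) for floating bodies. For a boundary point $\zeta$ of a convex body, the *rolling radius* is the largest radius of a ball that lies in the body and contains $\zeta$. Their Lemma 4 states that, if the body contains a unit ball and $0\le t\le1$, the points with rolling radius at least $t$ make up at least a fraction $(1-t)^{d-1}$ of the surface area.

LEMMA A.4. *For $p\ge0$ and $t>0$, we have $\int L^pd\omega<\infty$ and $\int_{\{m\le t\}}L^p\,dP_0\le C_pt^{1-\alpha}$. Moreover,*

$$\limsup_{t\downarrow0}t^{\alpha-1}\int_{\{m\le t\}}L\,dP_0\le\int L\,d\omega.\tag{25}$$

PROOF. Let $K_j=\{L\le j+1\}$, $j\ge1$. Choose the origin so that $K_1$ contains a ball of radius $r_0$ centered there. Since $f_0$ has exponential tails, $K_j$ has diameter at most $Cj$. Let $r_j$ be the rolling radius of $K_j$, truncated at $r_0$. As $\alpha<1$, the lemma just quoted gives

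$$\int_{\partial K_j}r_j^{-\alpha}\,d\sigma\le Cj^{d-1}.\tag{26}$$

On $\partial K\cap\{j\le L<j+1\}$ we have $\kappa\le r_j^{1-d}$ and $f_0\le Ce^{-j}$. This proves $\int L^pd\omega<\infty$.

Now let $j\le L(x)<j+1$, and write $x=(1-\varepsilon)\zeta$ with $\zeta\in\partial K_j$. Then $M(x)\supset(K_j-x)\cap(x-K_j)$. Form the Minkowski combination, with weights $1-\varepsilon$ and $\varepsilon$, of the rolling ball at $\zeta$ and the central ball. This is a ball in $K_j$, of radius at least $r_j(\zeta)$, that contains $x$ at distance $\varepsilon r_0$ from its boundary. Intersecting it with its reflection in $x$, we find

$$m(x)\ge ce^{-j}\varepsilon^{(d+1)/2}r_j(\zeta)^{(d-1)/2}.$$

Thus $m(x)\le t$ forces $\varepsilon\le C(te^j)^{1-\alpha}r_j(\zeta)^{-\alpha}$. Along the ray with direction $\vartheta=\zeta/|\zeta|$, therefore,

$$t^{\alpha-1}\int_0^\infty\bigl(\mathbf 1_{\{m\le t,\ j\le L<j+1\}}L^pf_0\bigr)(\rho\vartheta)\,\rho^{d-1}d\rho\le C_pj^pe^{-\alpha j}|\zeta|^dr_j(\zeta)^{-\alpha}.\tag{27}$$

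Since $|\zeta|^dd\vartheta=|\langle\zeta,\nu\rangle|\,d\sigma\le Cj\,d\sigma$, (26) shows that the right side, integrated over $\vartheta$, is summable in $j$. This proves the second assertion.

The bound (27) does not depend on $t$. So, for (25), we may restrict the integral to $\{L<j_0\}$ and take the upper limit ray by ray. By Lemma A.3(a), $m$ is bounded away from zero on compact subsets of $\operatorname{int}K$. A ray therefore contributes only if it leaves $K$ at a point $\xi$ with $f_0(\xi)>0$, and then only an arbitrarily short final segment matters. We may assume that $\xi$ is regular.

Put $x=(1-\varepsilon)\xi$ and $\delta=\varepsilon|\langle\xi,\nu\rangle|$. As $\varepsilon\to0$ we have $\varphi_0(x)\to\varphi_0(\xi)$. Hence eventually $M(x)\supset(K^q-x)\cap(x-K^q)$, with $q=\varphi_0(\xi)-\frac12$. Rescale by $\delta^{-1/2}$ in tangential directions and by $\delta^{-1}$ in the normal direction. Then $x$ tends to $(0,1)$, and the expansion of $K^q$ at $\xi$ gives, for each $\lambda>0$,

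$$m(x)\ge(1-o(1))f_0(\xi)\det(S+\lambda I)^{-1/2}\delta^{(d+1)/2}.$$

Letting $\lambda\downarrow0$, we see that the upper limit along the ray is at most

$$L(\xi)f_0(\xi)^\alpha\kappa(\xi)^{1/(d+1)}\,|\xi|^d/|\langle\xi,\nu\rangle|.$$

Its integral over $\vartheta$ is $\int L\,d\omega$. □

**Uniformity of the local coordinates.** For $a\in\mathbb R^{d-1}$, let $\xi_n(a)$ be the point of $\partial K$ near $\xi$ whose $z$-coordinate in the frame $A_{n,\xi}$ equals $a$.

LEMMA A.5. *There is an increasing sequence of compact sets $G$ of curved points, with $\omega(\partial K\setminus G)\to0$, such that $\varphi_0$ is continuous on each $G$ and the following hold.*

(a) *Near the origin, $A_{n,\xi}^{-1}K$ is the epigraph of a convex function that tends to $|z|^2/2$, uniformly for bounded $z$ and $\xi\in G$.*

(b) *Uniformly for $\xi\in G$ and bounded $a$ with $\xi_n(a)\in G$, we have $A_{n,\xi}^{-1}A_{n,\xi_n(a)}\to\tau_a$, and $n^\alpha\omega$ has density $1+o(1)$ in the coordinate $a$. For almost every $\xi\in G$ and every $R$, the set $\{|a|\le R:\xi_n(a)\notin G\}$ has measure $o(1)$.*

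(c) *For every bounded Borel set $B\subset\{|z|_\infty\le R/2\}$,*

$$\sup_x\;n^\alpha\omega\{\xi\in G:A_{n,\xi}^{-1}x\in B\}\le R^{d-1}+o(1).$$

PROOF. By the theorems of Lusin and Egorov, choose $G$ so that $\nu$, $S$, $E_\xi$ and $\varphi_0$ are continuous on it and the second-order expansion of $\partial K$ is uniform on it. This gives (a).

(b) Write $\xi'=\xi_n(a)$ and $\Psi=A_{n,\xi}^{-1}A_{n,\xi'}$. By (a), $\Psi(0)\to(a,|a|^2/2)$. By continuity of the frames, the linear part of $\Psi$ is, up to $o(1)$, of the form $(z,h)\mapsto(z,h+\langle a_n,z\rangle)$. The map $\Psi$ sends $\{h=0\}$ to a supporting hyperplane of $A_{n,\xi}^{-1}K$ at $\Psi(0)$. Subgradients of convex functions converging to $|z|^2/2$ converge to its gradient, so $a_n\to a$.

For the same reason, the slope of $\partial K$ over the tangent plane at $\xi$ is uniformly small at $\xi'$. Thus

$$n^\alpha\omega(d\xi')=(1+o(1))\,n^\alpha\kappa^{1/(d+1)}f_0^\alpha\,s^{d-1}\kappa^{-1/2}\,da=(1+o(1))\,da$$

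by (5). The last assertion of (b) is Lebesgue's density theorem.

(c) Suppose $A_{n,\xi}^{-1}x=(z,h)\in B$ for one $\xi\in G$. Any other $\xi'\in G$ with $A_{n,\xi'}^{-1}x\in B$ lies within $O(n^{-1/(d+1)})$ of $\xi$, so it equals $\xi_n(a)$ with $a$ bounded. By (b), the $z$-coordinate of $A_{n,\xi'}^{-1}x$ is $z-a+o(1)$. Hence $|z-a|_\infty\le R/2+o(1)$, and the density statement in (b) gives the bound. □
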